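\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\sect}[1]{\par\bigskip\bigskip\centerline{{\bf #1}}\par\medskip}

\begin{document}
\title[Gauss maps of complete intersections]
{Generic injectivity of Gauss maps\\ of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the conjecture of Kleiman and Piene that the Gauss map of a
smooth nonlinear complete intersection is generically injective in any
characteristic. The main step applies to any smooth projective variety:
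if the normal bundle twisted by $\cO(-3)$ has a symmetric power with a
nonzero section, then a general tangent hyperplane has only one point of
contact. The number $3$ cannot be lowered. The proof compares the degrees
of Schubert classes on the family of lines joining two points of contact.
\end{abstract}
\maketitle

\bigskip
\centerline{Introduction}

\bigskip\noindent
Let $k$ be an algebraically closed field of characteristic $p>0$, and let
$X\subset\bP^N$ be a smooth irreducible closed subvariety of dimension
$n$, where $0<n<N$. Write $T_x\subset\bP^N$ for the embedded tangent
space at $x\in X$. The Gauss map
$$
\gamma:X\to\bG(n,N)
$$
sends $x$ to $T_x$. The conormal variety $C$ consists of the pairs
$(x,\xi)$ where $\xi$ is a hyperplane containing $T_x$. Its second
projection
$$
\pi:C\to X^\vee\subset(\bP^N)^\vee
$$
has the dual variety as its image. We call a morphism generically
injective if the fiber over a general point of its image is a single
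point, as a set. For $\pi$ this says that a general tangent hyperplane is
tangent at only one point. It implies the same property for $\gamma$.

\head{Theorem~1.}
{\it If $X$ is a nonlinear complete intersection, then $\gamma$ is
generically injective. Equivalently, the extension $k(X)/k(\gamma(X))$ is
purely inseparable.}

\medskip
This was conjectured by Kleiman and Piene [6], who proved it for
$n\le2$; see also Kaji [3] for curves. Noma [7] proved it for complete
intersections of general type with $n\ge3$, by combining a criterion of
Kaji with the stability of the Frobenius pull-backs of the tangent
bundle. To my knowledge the Fano and Calabi--Yau cases with $n\ge3$ had
remained open. Our proof does not depend on these results, and makes no
use of the canonical class.

In characteristic zero the Gauss map of every smooth nonlinear variety
is birational onto its image, see [11]. In characteristic $p$ it can be
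inseparable, even for a smooth plane curve [10]. Moreover, Theorem~1 is
false without some hypothesis on $X$. There are smooth curves whose
general tangent line has several points of contact (Kaji [2], [3],
Rathmann [9]), and similar examples in higher dimension (Noma [8]).

Apart from the case of quadrics, Theorem~1 is a consequence of the next
result, in which $X$ need not be a complete intersection. Let $\cN$ be
the normal bundle of $X$ in $\bP^N$.

\head{Theorem~2.}
{\it Assume $H^0(X,(\Sym^a\cN)(-3a))\ne0$ for some $a>0$. Then $\pi$ is
generically injective, and hence so is $\gamma$.}

\medskip
For every $p$ and $a$, both conclusions fail if $3a$ is replaced by a
smaller integer, see (3.2). For the proof we consider the pairs of points
having a common tangent hyperplane. The study of such a correspondence,
for common tangent spaces, goes back to [3] and [6]. The line joining the
two points lies in the hyperplane, and so an alternating sum of degrees
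of Schubert classes is zero. The new point is that the hypothesis on
$\cN$ makes these degrees nonincreasing. The sum can then vanish only for
very special families of lines, which we exclude directly.

\head{Corollary~1.}
{\it Assume $X$ is the scheme-theoretic intersection of an
$(n+1)$-dimensional closed subvariety of $\bP^N$ with a hypersurface of
degree at least $3$. Then $\pi$ and $\gamma$ are generically injective.}

\medskip
No generality is required of the hypersurface. Intersections of quadrics
do not satisfy the hypothesis of Theorem~2, and are treated separately.

\head{Theorem~3.}
{\it If $X$ is a complete intersection of quadrics, then $\gamma$ is
injective. If in addition $p\ne2$, then $\pi$ is birational.}

\medskip
Theorems~2 and 3 determine the degree of the dual variety up to a power
of~$p$.

\head{Corollary~2.}
{\it Let $X$ be a complete intersection of type $(d_1,\dots,d_r)$ with
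all $d_i\ge2$. If $p=2$, assume that some $d_i$ is at least $3$. Then
$X^\vee$ is a hypersurface, $\pi$ is finite and purely inseparable, say
of degree $p^e$, and
$$
p^e\deg X^\vee=d_1\cdots d_r\sum_{i_1+\dots+i_r=n}
(d_1-1)^{i_1}\cdots(d_r-1)^{i_r}.
$$
Each singular member of a general pencil of hyperplane sections of $X$
has exactly one singular point.}

\medskip
Section~1 contains the inequalities for families of lines and the proof
of Theorem~2. The other statements are proved in Section~2. Section~3
gives hypersurfaces with inseparable Gauss maps, and curves showing that
Theorem~2 is sharp.

\sect{1. Lines contained in tangent hyperplanes}

\head{1.1.~Conormal variety.}
Write $\bP^N=\bP(V)$ for the space of one-dimensional subspaces of $V$,
and put
$$
m=N-1.
$$
Varieties are reduced and irreducible, and we omit pull-backs from the
notation for bundles and their classes. Let $\cT\subset V\otimes\cO_X$ be
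the subbundle of rank $n+1$ with $\bP(\cT_x)=T_x$. The Euler sequence
gives
$$
0\to\cT\to V\otimes\cO_X\to\cN(-1)\to0.
\leqno(1.1.1)
$$
Thus $C$ is the projective bundle of rank one quotients of $\cN(-1)$. It
is a smooth projective variety of dimension $m$.

Let $h$ and $H$ be the hyperplane classes of $\bP^N$ and $(\bP^N)^\vee$.
Then $\cO_C(H)$ is the tautological quotient of $\cN(-1)$, so that
$$
H^0\bigl(C,\cO_C(a(H-2h))\bigr)=H^0\bigl(X,(\Sym^a\cN)(-3a)\bigr).
\leqno(1.1.2)
$$

If $T_x=T_{x'}$ and $(x,\xi)\in C$, then $(x',\xi)\in C$. Since $C\to X$
is surjective, this shows that $\gamma$ is generically injective whenever
$\pi$ is.

\head{1.2.~Schubert classes.}
Let $G=\bG(1,N)$ be the Grassmannian of lines, with universal sequence
$$
0\to\cS\to V\otimes\cO_G\to\cQ\to0.
$$
The ranks of $\cS$ and $\cQ$ are $2$ and $m$. We use two series of
Schubert classes, see [1], 14.7. For $0\le j\le m$, the class
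$\sigma_j=c_j(\cQ)$ is that of the lines meeting a given linear subspace
of codimension $j+1$. For $1\le j\le m$, the class
$\sigma_{j,1}=c_2(\cS)\sigma_{j-1}$ is that of the lines which lie in a
given hyperplane $P$ and meet a given linear subspace of codimension $j$
in $P$. Set $\sigma_{0,1}=0$. The relation $c(\cS)c(\cQ)=1$ gives
$$
\sigma_1\sigma_j=\sigma_{j+1}+\sigma_{j,1}\qquad(0\le j<m).
\leqno(1.2.1)
$$

Let $W$ be a projective variety of dimension $w$, with morphisms
$\ell:W\to G$ and $\xi:W\to(\bP^N)^\vee$. Let $\Omega\subset G$ be a
general translate of a Schubert variety of codimension $b\le w$, and
$\alpha$ its class. We need the following two facts.

\medskip\noindent
(1.2.2)\quad The intersection number $\alpha H^{w-b}$ on $W$ is
nonnegative.

\medskip\noindent
(1.2.3)\quad It is positive if $\dim\xi(W)=w$ and $\Omega$ meets
$\ell(W)$.

\medskip
The dimension statement in Kleiman's transversality theorem ([4],
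Theorem~2(i)) holds in every characteristic. It says that
$\ell^{-1}(\Omega)$ is empty or of pure dimension $w-b$. The class
$\alpha\cap[W]$ is therefore a sum of the components of
$\ell^{-1}(\Omega)$ with positive multiplicities, see [1], 7.1 and 8.1.
This gives (1.2.2). If $\dim\xi(W)=w$, apply the same theorem to the
components of the proper closed subset of $W$ where $\xi$ is not
quasi-finite. We find that no component of $\ell^{-1}(\Omega)$ lies in
this subset. Each component thus has positive degree with respect to $H$,
which gives (1.2.3).

\head{1.3.~Proposition.}
{\it Let $W,\ell,\xi$ be as in {\rm(1.2)}, with $\dim W=\dim\xi(W)=m$.
Assume that the line $\ell(z)$ lies in the hyperplane $\xi(z)$ for every
$z\in W$. Assume also that a positive multiple of $H-\sigma_1$ is the
class of an effective Cartier divisor on $W$, possibly zero. Then
$$
\sigma_1H^{m-1}=H^m,
\leqno(1.3.1)
$$
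and at least one of the following holds:

\smallskip
{\rm(a)} the union of the lines $\ell(z)$ has dimension at most $2$;

{\rm(b)} all the lines $\ell(z)$ pass through one point.}

\medskip\noindent
{\it Proof.}
Put $s_j=\sigma_jH^{m-j}$ for $0\le j\le m$, and $s_j=0$ for $j>m$. Since
$\ell(z)\subset\xi(z)$, the surjection $V\otimes\cO_W\to\cO_W(H)$ factors
through $\cQ$. The kernel of $\cQ\to\cO_W(H)$ is locally free of rank
$m-1$, and its total Chern class is $c(\cQ)/(1+H)$. The vanishing of its
$m$-th Chern class reads
$$
\sum_{j\ge0}(-1)^js_j=0.
\leqno(1.3.2)
$$

On the other hand, (1.2.1) gives for $0\le j<m$
$$
s_j-s_{j+1}=(H-\sigma_1)\,\sigma_jH^{m-j-1}+\sigma_{j,1}H^{m-j-1}.
\leqno(1.3.3)
$$
Both terms on the right are nonnegative. For the second this is (1.2.2)
on $W$. For the first it is (1.2.2) on each component of the given
effective divisor. We also have $s_m\ge0$, so
$s_0\ge s_1\ge s_2\ge\cdots$. Grouping the terms of (1.3.2) in pairs, we
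obtain
$$
s_0=s_1,\qquad s_2=s_3.
$$
The first equality is (1.3.1).

If $m=1$, then (a) is trivial. If $m\ge2$ and $s_2=0$, then by (1.2.3) a
general linear subspace of codimension $3$ meets none of the lines, and
(a) holds.

Suppose now $s_2=s_3>0$, and put $Y=\ell(W)$. Then $m\ge3$ and
$\dim Y\ge3$, because $s_3\ne0$. By (1.3.3) with $j=2$,
$$
\sigma_{2,1}H^{m-3}=0.
\leqno(1.3.4)
$$
For a line $l$, let $l^\perp\subset(\bP^N)^\vee$ be the
$(N-2)$-dimensional linear space of hyperplanes containing it. The
incidence variety
$$
I=\{(l,P):l\in Y,\ P\in l^\perp\}
$$
is irreducible of dimension $\dim Y+N-2\ge N+1$. Let $\Theta$ be its
image in $(\bP^N)^\vee$. Every fiber of $I\to\Theta$ has positive
dimension. Hence for $P\in\Theta$ the lines of $Y$ lying in $P$ sweep out
a closed set of dimension at least $2$, which meets every linear subspace
of codimension $2$ in $P$. By (1.2.3) and (1.3.4) it follows that
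$\Theta\ne(\bP^N)^\vee$. As $\Theta$ contains $\xi(W)$, it is an
irreducible hypersurface.

Fix $P\in\Theta$. The union of the spaces $l^\perp$ with $l\in Y$ and
$l\subset P$ is closed in $\Theta$. It contains infinitely many distinct
subvarieties of codimension one, so it is all of $\Theta$. Each of these
linear spaces contains $P$. Thus any two points of $\Theta$ are joined by
a line in $\Theta$, and $\Theta$ is a hyperplane of $(\bP^N)^\vee$. Let
$v\in\bP^N$ be the corresponding point. For $l\in Y$ the inclusion
$l^\perp\subset\Theta$ means $v\in l$, and we get (b). \qed

\head{1.4.~Proof of Theorem~2.}
We may assume that $X$ spans $\bP^N$. Indeed, let $\cN'$ be the normal
bundle of $X$ in its linear span $\bP'$. By (1.1.1), $\cN$ is the direct
sum of $\cN'$ and copies of $\cO_X(1)$. So $(\Sym^a\cN)(-3a)$ is a direct
sum of bundles
$$
(\Sym^b\cN')(-3b-2(a-b)),\qquad0\le b\le a,
$$
and one of them has a nonzero section. As $n>0$, we must have $b>0$ and
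$\cN'\ne0$. Multiplying by a nonzero section of $\cO_X(2(a-b))$, we see
that $X\subset\bP'$ satisfies the hypothesis. Finally, a general tangent
hyperplane in $\bP^N$ cuts $\bP'$ in a general tangent hyperplane, with
the same points of contact.

By (1.1.2) there is an effective divisor $\Gamma\in|a(H-2h)|$ on $C$. If
$\dim X^\vee<m$, then through a point of $C\setminus\Gamma$ there is an
irreducible curve contracted by $\pi$. On this curve $H$ has degree zero
and $h$ has positive degree. So $\Gamma$ has negative degree on a curve
not contained in it, which is impossible. Therefore $\dim X^\vee=m$, and
$\pi$ is generically finite.

Suppose that the general fiber of $\pi$ has at least two points. Then
$$
\{(x_1,x_2,\xi):(x_1,\xi),(x_2,\xi)\in C,\ x_1\ne x_2\}\subset C\times C
$$
has an irreducible component $Z$ dominating $X^\vee$. It has dimension
$m$, and both its projections to $C$ are dominant. Let
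$W\subset C\times C\times G$ be the closure of the graph of the morphism
$Z\to G$ given by the line $\overline{x_1x_2}$. Let $h_1,h_2$ be the
pull-backs of $h$ by the two surjections $W\to C$. The two pull-backs of
$H$ coincide.

The incidences $x_i\in\ell\subset\xi$ are closed conditions, so they hold
at every point of $W$. We thus have a morphism
$$
\cO_W(-h_1)\oplus\cO_W(-h_2)\to\cS,
$$
which is an isomorphism where $x_1\ne x_2$. Its determinant shows that
$h_1+h_2-\sigma_1$ is effective. Consequently
$$
2a(H-\sigma_1)=a(H-2h_1)+a(H-2h_2)+2a(h_1+h_2-\sigma_1)
\leqno(1.4.1)
$$
is a sum of three effective classes, the first two being the pull-backs
of $\Gamma$. So Proposition~(1.3) applies to $W$. By (1.3.1), each of the
three terms has zero intersection with $H^{m-1}$. Using the projection
formula, we get
$$
H^m=2h_1H^{m-1}\ \text{ on }W,\qquad\Gamma H^{m-1}=0\ \text{ on }C.
\leqno(1.4.2)
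$$
It remains to exclude the two cases of the proposition.

In case (b), let $v$ be the common point of the lines. Since $x_1\ne v$
at a general point of $W$, the points $v$ and $x_1$ define a morphism
$\cO_W\oplus\cO_W(-h_1)\to\cS$ which is generically an isomorphism. Hence
$h_1-\sigma_1$ is effective, and
$$
H^m=\sigma_1H^{m-1}\le h_1H^{m-1}=\tfrac12H^m.
$$
This contradicts $H^m>0$.

In case (a), the union of the lines is irreducible and contains $X$, so
$n\le2$. If $n=2$, this union is $X$. Each line $l$ of the family then
moves on the smooth surface $X$, so its self-intersection $(l^2)$ is
nonnegative. The normal bundle sequence of $l\subset X\subset\bP^N$ gives
$$
\deg\cN(-1)|_l=1-(l^2)\le1.
$$
By (1.1.1) the bundle $\cN(-1)|_l$ is globally generated, so it is a sum
of line bundles of degree $0$ or $1$. Hence $\cN(-3)|_l$ is a sum of
negative line bundles. Every section of $(\Sym^a\cN)(-3a)$ then vanishes
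on all these lines, and so on $X$. This is contrary to the hypothesis.

If $n=1$, then $\pi$ is finite because $X$ lies in no hyperplane. So $H$
is ample on $C$, and $\Gamma=0$ by (1.4.2). Thus $H$ is numerically
equivalent to $2h$. This forces the fibers of $C\to X$ to be points, so
$X$ is a plane curve, say of degree $d$. Then $H=(d-1)h$, and $d=3$. But
a line cannot be tangent to a smooth cubic at two points, by B\'ezout's
theorem. Theorem~2 is proved. \qed

\sect{2. Complete intersections}

\head{2.1.~Proof of Corollary~1.}
Let $X'$ be the given subvariety, and $d$ the degree of the hypersurface.
Since $X$ is a smooth Cartier divisor on $X'$, the latter is smooth along
$X$. The normal bundle $\cO_X(d)$ of $X$ in $X'$ is therefore a subbundle
of $\cN$. As $d\ge3$, Theorem~2 applies with $a=1$. \qed

\head{2.2.~Finiteness.}
Let $X$ be a complete intersection of type $(d_1,\dots,d_r)$ with all
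$d_i\ge2$. Then
$$
\cN(-1)=\bigoplus_{i=1}^r\cO_X(d_i-1).
\leqno(2.2.1)
$$
By (1.1.1), the pull-back by $\gamma$ of the Pl\"ucker line bundle is the
determinant of (2.2.1). It is ample, so $\gamma$ is finite. On $C$, the
class $H-h$ is globally generated by (2.2.1), and $H+h$ is ample. Hence
$H$ is ample, $\pi$ is finite, and $X^\vee$ is a hypersurface.

\head{2.3.~Intersections of quadrics.}
In (2.3)--(2.5) we assume $d_1=\dots=d_r=2$. Let $Q_\lambda$, for
$\lambda$ in an $r$-dimensional vector space $\Lambda$, be the quadratic
forms defining $X$. Their polar forms are
$$
B_\lambda(x,y)=Q_\lambda(x+y)-Q_\lambda(x)-Q_\lambda(y).
$$
Let $\hX\subset V$ be the affine cone over $X$. We use the same letter
for a nonzero vector and the point it defines. For $0\ne x\in\hX$ we have
$$
\cT_x=\{y\in V:B_\lambda(x,y)=0\text{ for all }\lambda\in\Lambda\},
$$
and the smoothness of $X$ means the following.

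\medskip\noindent
(2.3.1)\quad The map $\lambda\mapsto B_\lambda(x,\cdot)$ is an isomorphism
from $\Lambda$ onto the annihilator of $\cT_x$ in $V^*$.

\medskip
In particular $C=X\times\bP(\Lambda)$, and
$\pi(x,\lambda)=[B_\lambda(x,\cdot)]$. If $x,y$ are distinct points of
$X$ with $y\in T_x$, then every $Q_\lambda$ vanishes on their span, so
the line $\overline{xy}$ lies in $X$.

\head{2.4.~Lemma.}
{\it Assume $r\ge2$. Let $R\subset X\times X$ be a closed subset disjoint
from the diagonal, such that $\overline{xy}\subset X$ for all
$(x,y)\in R$. Then the first projection $R\to X$ is not surjective.}

\medskip\noindent
{\it Proof.}
Suppose it is surjective. Cutting a dominant component by general very
ample divisors, we find a subvariety $R'\subset R$ of dimension $n-1$
whose image in $X$ has dimension $n-1$. Let $h_1,h_2$ be the two
pull-backs of $h$ to $R'$. They are globally generated, and
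$h_1^{n-1}>0$.

Since $R'$ does not meet the diagonal,
$\cS=\cO(-h_1)\oplus\cO(-h_2)$ is a subbundle of $V\otimes\cO_{R'}$. Let
$\rho:P\to R'$ be the corresponding family of lines. It has dimension $n$
and maps to $X$. Let $\zeta$ be the pull-back of $h$ by this map. A line
in $X$ lies in the tangent space at each of its points. So on $P$ the
bundle $\cS$ is a subbundle of $\cT$, with quotient of rank $n-1$. By
(1.1.1) and (2.2.1), the dual of this quotient has total Chern class
$$
\frac1{(1-\zeta)^r(1+h_1)(1+h_2)}.
\leqno(2.4.1)
$$
The part of degree $n$ of (2.4.1) is therefore zero.

We have $(\zeta-h_1)(\zeta-h_2)=0$, $\rho_*1=0$ and $\rho_*\zeta=1$. So
for a power series $f$, the class $\rho_*f(\zeta)$ is the formal divided
difference $(f(h_1)-f(h_2))/(h_1-h_2)$. The direct image of (2.4.1) is
thus
$$
\frac1{(1-h_1^2)(1-h_2^2)}\sum_{i=0}^{r-1}
\frac1{(1-h_1)^i(1-h_2)^{r-1-i}}.
$$
All coefficients of this series are nonnegative. That of $h_1^{n-1}$ is
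positive, because $r\ge2$. Hence its part of degree $n-1$ has positive
degree on $R'$, a contradiction. \qed

\head{2.5.~Proof of Theorem~3.}
Suppose $T_x=T_y$ with $x\ne y$. By (2.3) the line $\overline{xy}$ lies
in $X$. For a point $z$ of this line, $B_\lambda(z,\cdot)$ is a linear
combination of $B_\lambda(x,\cdot)$ and $B_\lambda(y,\cdot)$, and so
vanishes on $\cT_x$. Hence $T_z\supset T_x$, and the two spaces are equal
by dimension. Thus $\gamma$ contracts the line, contrary to (2.2). This
proves the first assertion.

Assume now $p\ne2$. For $(x,\lambda)\in C$, let $K(x,\lambda)$ be the
radical of the restriction of $B_\lambda$ to $\cT_x$. It contains $x$.
Let $U\subset C$ be the dense open subset where its dimension is minimal.
We claim that
$$
K(x,\lambda)=kx\qquad\text{for }(x,\lambda)\in U.
\leqno(2.5.1)
$$

First we recall the standard argument showing that
$K(x,\lambda)\subset\hX$ for $(x,\lambda)\in U$. Let $E$ be a complement
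of $K(x,\lambda)$ in $\cT_x$, and take $0\ne y\in K(x,\lambda)$ and
$\mu\in\Lambda$. The determinant of $B_{\lambda+t\mu}$ on $E\oplus ky$ is
$$
t\,B_\mu(y,y)\det(B_\lambda|_E)+O(t^2).
$$
It vanishes identically, since the rank of $B_\lambda$ on $\cT_x$ is
maximal. Hence $2Q_\mu(y)=B_\mu(y,y)=0$, and $y\in\hX$.

Next fix $\lambda$ so that $X\times\{\lambda\}$ meets $U$, and write
$\Lambda=k\lambda\oplus\Lambda'$. Let $R\subset X\times X$ be the image
of the closed set
$$
\{(x,y,\mu)\in X\times X\times\bP(\Lambda'):
y\in T_x,\ B_\lambda(y,\cdot)\wedge B_\mu(x,\cdot)=0\}.
$$
It does not meet the diagonal, by (2.3.1). The first projection of $R$ is
not surjective: this is Lemma~(2.4) if $r\ge2$, and $R$ is empty if
$r=1$. So we can choose $x$ outside its image with $(x,\lambda)\in U$.

Suppose there is $y\in K(x,\lambda)\setminus kx$. By (2.3.1),
$$
B_\lambda(y,\cdot)=B_{\mu+t\lambda}(x,\cdot)
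\qquad\text{for some }\mu\in\Lambda',\ t\in k.
$$
Replacing $y$ by $y-tx$, we may assume $t=0$. As $y$ is a nonzero vector
of $\hX$, (2.3.1) applied to $y$ shows that $\mu\ne0$. Then $(x,y)\in R$,
contrary to the choice of $x$. So the minimal dimension of the radical is
$1$, and (2.5.1) follows.

We conclude by the usual biduality argument, see [5]. The map
$(x,\lambda)\mapsto B_\lambda(x,\cdot)$ sends
$(\hX\setminus0)\times(\Lambda\setminus0)$ to the cone over $X^\vee$,
which has dimension $N$. Its differential is
$$
\cT_x\oplus\Lambda\ni(w,\mu)\mapsto B_\lambda(w,\cdot)+B_\mu(x,\cdot).
$$
The annihilator in $V$ of the image of this linear map is
$K(x,\lambda)$. Since $\pi$ is finite, a general $\xi\in X^\vee$ is a
smooth point with $\pi^{-1}(\xi)\subset U$. For
$(x,\lambda)\in\pi^{-1}(\xi)$, the image of the differential is the
hyperplane $x^\perp\subset V^*$ by (2.5.1). It must then be the whole
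tangent space of the cone at $\xi$. Hence $\pi$ is separable. Moreover
$\xi$ determines $x$, and then also $\lambda$ by (2.3.1). So $\pi$ is
birational. \qed

\head{2.6.~Proof of Theorem~1.}
Replacing $\bP^N$ by the subspace defined by the linear equations, we may
assume that $X$ has type $(d_1,\dots,d_r)$ with $r\ge1$ and all
$d_i\ge2$. If some $d_i\ge3$, then $H^0(X,\cN(-3))\ne0$ by (2.2.1), and
Theorem~2 applies. Otherwise Theorem~3 applies. The two forms of the
statement are equivalent because $\gamma$ is finite, and the number of
points in a general fiber is the separable degree. \qed

\head{2.7.~Proof of Corollary~2.}
By (2.2), $\pi$ is finite and $X^\vee$ is a hypersurface. By Theorem~2 or
Theorem~3, $\pi$ is generically injective, and hence purely inseparable.
We have $p^e\deg X^\vee=H^m$ on $C$. The direct image of $H^m$ on $X$ is
the complete symmetric polynomial of degree $n$ in the Chern roots
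$(d_i-1)h$ of (2.2.1). Since $h^n=d_1\cdots d_r$, we get the formula.

The singular points of $X\cap\xi$ are the points of $\pi^{-1}(\xi)$. The
hyperplanes with more than one such point lie in a closed subset of
codimension at least $2$ in $(\bP^N)^\vee$, which a general line avoids.
\qed

\head{2.8.~Remarks.}
(i) A finite purely inseparable surjection between normal varieties is a
homeomorphism. So in Theorem~1, $X$ is homeomorphic to the normalization
of $\gamma(X)$. Likewise in Corollary~2, $C$ is homeomorphic to the
normalization of $X^\vee$.

\medskip
(ii) The first assertion of Theorem~3 holds for every $p$, so Theorem~1
has no exceptional case. For intersections of quadrics in characteristic
$2$, the stronger statement that $\pi$ is generically injective is not
proved here. The argument of (2.5) fails because $B_\mu(y,y)=0$ no longer
implies $Q_\mu(y)=0$.

\sect{3. Examples}

\head{3.1.~Inseparable Gauss maps.}
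Let $N\ge2$, and let $g=(g_0:\dots:g_N)$ be an endomorphism of $\bP^N$
given by forms of degree $b\ge1$ without common zero. Put
$$
F=x_0g_0^p+\dots+x_Ng_N^p.
$$
Then $\partial F/\partial x_i=g_i^p$, so $F$ defines a smooth
hypersurface $X$ of degree $pb+1$. It is Fano if $pb<N$. Its Gauss map is
the composition of $g|_X$ with the $p$-th power map on the coordinates.
The differential of $\gamma$ is therefore zero, and biduality gives no
information on its fibers.

By Theorem~1, the restriction $g|_X$ is generically injective for every
$g$, although a general fiber of $g$ itself may have $b^N$ points. When
$g$ is the identity we get the Fermat hypersurface of degree $p+1$, as in
[10].

\head{3.2.~Sharpness of Theorem~2.}
Let $a,a'$ be positive integers with $a'<3a$, and let $s\ge2$. We
construct a smooth rational curve $X\subset\bP^5$ such that
$$
H^0\bigl(X,(\Sym^a\cN)(-a')\bigr)\ne0,
\leqno(3.2.1)
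$$
while a general tangent line is tangent at $s$ points. The idea of
obtaining multiple tangents from the graph of an inseparable map is not
new, see [2], [9]. We choose the surface containing the graph so that the
normal bundle is very unbalanced.

For $b\ge1$, embed $\bP^1\times\bP^1$ in $\bP^1\times\bP^2$ by
$$
(w,t)\mapsto\bigl(w,\ (w_0^bt_0:w_1^bt_0+w_0^bt_1:w_1^bt_1)\bigr).
$$
The image is the projectivization of a subbundle
$\cU\cong\cO(-b)^{\oplus2}$ of $\cO_{\bP^1}^{\oplus3}$, with quotient
$\cO(2b)$. Compose with the Segre embedding in $\bP(V)=\bP^5$, where
$V=k^2\otimes k^3$. The hyperplane class has bidegree $(b+1,1)$. The
curves $\{w\}\times\bP^1$ become pairwise distinct lines $l_w$, given by
the subbundle $\cU(-1)\subset V\otimes\cO_{\bP^1}$. The quotient by this
subbundle contains
$$
\cO(-1)^{\oplus3}/\,\cU(-1)\cong\cO(2b-1).
\leqno(3.2.2)
$$

Let $u:\bP^1\to\bP^1$ be the composition of the $p$-th power map with a
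separable morphism of degree $s$. Put $q=\deg u=ps$, and let
$X=\{(u(t),t)\}$. This is a smooth rational curve of degree $q(b+1)+1$.
Since $du=0$, its tangent line at $(u(t),t)$ is $l_{u(t)}$. A general
fiber of $\gamma$ thus has $s$ points, and neither $\gamma$ nor $\pi$ is
generically injective.

By (1.1.1) and (3.2.2), $\cN(-1)$ contains $u^*\cO(2b-1)$. So $\cN$
contains a line bundle of degree
$$
q(2b-1)+q(b+1)+1=3qb+1.
$$
Hence $(\Sym^a\cN)(-a')$ contains a line bundle of degree
$$
a(3qb+1)-a'\bigl(q(b+1)+1\bigr)=(3a-a')qb+a-a'(q+1).
$$
This is nonnegative for large $b$, and then (3.2.1) holds.

\end{document}
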